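\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The regularity threshold for stable blowup in the critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the sharp regularity threshold in the $L^q$-based Besov and Sobolev scales for the stability of ODE blowup in the quintic wave equation on $\R^{1+3}$, without symmetry assumptions. It is $\max\{\frac3q-\frac12,\frac12+\frac1q,\frac{11}{20}\}$. In particular, the blowup is stable under small H\"older perturbations of order $s>\frac{11}{20}$ and unstable for $s<\frac{11}{20}$. For radial data, order $\frac12$ suffices for orbital stability.
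\end{abstract}

\maketitle

\section{Introduction}
\noindent Consider the focusing energy-critical wave equation in three dimensions,
\begin{equation}\label{eq:main}
\Box u:=(\partial_t^2-\Delta)u=u^5,\qquad u[0]:=(u(0,\cdot),\partial_tu(0,\cdot))=(f,g).
\end{equation}
The ODE blowup $u^T=c_3(T-t)^{-1/2}$, $c_3=(\frac34)^{1/4}$, and its Lorentz transforms
\[ u^{T,a}(t,x)=c_3(1-|a|^2)^{\frac14}(T-t+a\cdot x)^{-\frac12},\qquad |a|<1, \]
are explicit solutions. Donninger \cite{Don17} proved that $u^1$ is asymptotically stable, in the backward lightcone of the blowup point above the origin, under small radial perturbations in $H^1\times L^2$. Among $L^2$-based Sobolev spaces the energy space is optimal.

We show that the blowup survives much rougher perturbations, with no symmetry, if they are measured in $L^q$ with $q>2$, and we determine how rough they may be. Put
\[ \mc B^s_q:=B^s_{q,\infty}\times B^{s-1}_{q,\infty}(\R^3),\qquad
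s_*(q):=\max\Big\{\frac3q-\frac12,\ \frac12+\frac1q,\ \frac{11}{20}\Big\}. \]
The space $\mc B^s_q$ contains $W^{s,q}\times W^{s-1,q}$, and $B^s_{\infty,\infty}$ is the H\"older space $C^s$ for $0<s<1$. We write
\[ \Gamma(T,x_0):=\{t\ge0,\ |x-x_0|<T-t\},\qquad \Gamma_\lambda(T,x_0):=\Gamma(T,x_0)\cap\{t>T-\lambda\}. \]
Solutions and the blowup time $T(x)$ are defined in Section \ref{sec:rough}.

\begin{theorem}\label{thm:main}
Let $1\le q\le\infty$, $s>s_*(q)$, and $0<\kappa<\min\{s-s_*(q),\frac18\}$. There exist $\delta_0,C>0$ such that the following holds if
\[ \delta:=\|(f,g)-u^1[0]\|_{\mc B^s_q}\le\delta_0 . \]
Eq.~\eqref{eq:main} has a unique solution $u$ in $\{0\le t<T(x)\}$, and $\|T-1\|_{C^{1,\kappa}(\R^3)}\le C\delta$. For every $x_0\in\R^3$, with $T_0=T(x_0)$ and $U(t,x)=u^{T_0,\nabla T(x_0)}(t,x-x_0)$,
\begin{equation}\label{eq:conv}
\|u-U\|_{L^5(\Gamma_\lambda(T_0,x_0))}\le C\delta\lambda^\kappa\,\|U\|_{L^5(\Gamma_\lambda(T_0,x_0))},\qquad 0<\lambda\le T_0 .
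\end{equation}
\end{theorem}

The threshold cannot be lowered.

\begin{theorem}\label{thm:sharp}
\textup{(a)} Let $1\le q\le\infty$ and $s<s_*(q)$. There are smooth, compactly supported perturbations of $u^1[0]$, arbitrarily small in $\mc B^s_q$, for which $T(0)\le\frac12$.

\textup{(b)} Let $2\le q\le20$ and $s=s_*(q)$. There are perturbations, arbitrarily small in $\mc B^s_q$, for which $T(0)=1$ and $u$ is self-similar in $\Gamma(1,0)$ but different from every $u^{1,a}$.
\end{theorem}

The three terms in $s_*(q)$ come from concentration at the initial time, from focusing at a point, and from focusing along a light ray. The last mechanism needs nonradial data, as the next result shows. For a function $\phi$ on $\Gamma(T,0)$ and $k\geq0$, let $\omega_k(\phi)$ be the supremum of $|x|^{1/2}|\phi|$ over $2^{-k}<T-t\le2^{1-k}$.

\begin{theorem}\label{thm:rad}
There exist $\delta_0,C>0$ such that the following holds for $\delta\le\delta_0$. Let $(f,g)$ be radial, and assume that the free wave $v$ with data $(f,g)-u^1[0]$ satisfies $|v|\le\delta|x|^{-1/2}$ in $\Gamma(2,0)$. Then there are $T$ with $|T-1|\le C\delta$ and a solution $u$ of Eq.~\eqref{eq:Duhamel} in $\Gamma(T,0)$ such that $|u-u^T|\le C\delta|x|^{-1/2}$ and
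\begin{equation}\label{eq:env}
\omega_k(u-u^T)\le C\delta2^{-k/8}+C\sum_{j\ge0}2^{-|k-j|/8}\omega_j(v).
\end{equation}
It is the only solution for which $(|u|-\frac13|x|^{-1/2})_+$ is bounded on every smaller cone.
\end{theorem}

If $(f_0,g_0)$ are the data of $v$, extended evenly in $r=|x|$, then
\[ v=\frac{G(t+r)-G(t-r)}{r},\qquad 2G(r)=rf_0(r)+\int_0^r\rho g_0(\rho)\,d\rho . \]
So Theorem \ref{thm:rad} applies whenever $G$ is small in $C^{1/2}$. This includes small radial perturbations in $\mc B^{1/2}_\infty$. It also includes those in $H^1\times L^2$ treated in \cite{Don17}, which correspond to $G\in H^1$.

\subsection{Rough solutions in lightcones}\label{sec:rough}
Let $E=\delta(t-|x|)/(4\pi|x|)$ be the forward fundamental solution of $\Box$, and set $\E F:=E*F$. This operator is positive and Poincar\'e invariant. With $u_{\rm lin}$ the free wave with data $(f,g)$, Eq.~\eqref{eq:main} reads
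\begin{equation}\label{eq:Duhamel}
u=u_{\rm lin}+\E(1_{t>0}\,u^5).
\end{equation}
In Section \ref{sec:spaces} we define spaces $Z^\kappa\subset L^5_{\rm loc}(\R^4)$, $\kappa>0$, which contain all bounded functions of bounded support.

\begin{definition}
A \emph{solution in $\Gamma(T,x_0)$} is a function that satisfies Eq.~\eqref{eq:Duhamel} there and, for each $T'<T$, has $1_{\Gamma(T',x_0)}u\in Z^\kappa$ for some $\kappa>0$. The \emph{blowup time} $T(x_0)$ is the supremum of all $T\geq0$ for which such a solution exists.
\end{definition}

Solutions are unique, and for smooth data they are the classical ones (Lemma \ref{lem:unique}).

\subsection{Related work}
Numerical evidence that ODE blowup is generic is given in \cite{BCT}. The radial energy-space result of \cite{Don17} was extended to other dimensions by Donninger and Rao \cite{DR} and by Wallauch \cite{Wal1}, who also treated supercritical powers \cite{Wal2}. Bringmann \cite{Bri} went below the energy space for radial \emph{random} perturbations.

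Without symmetry, Donninger and Sch\"orkhuber \cite{DS16} proved stability in $H^2\times H^1$, and Ostermann \cite{Ost} covered all dimensions and powers at higher regularity. The whole blowup surface was studied by Caffarelli and Friedman \cite{CF} under monotonicity assumptions, and by Kadar and Li \cite{KL} for very regular perturbations. Already for $q=2$, Theorem \ref{thm:main} lowers the nonradial requirement to $H^s\times H^{s-1}$, $s>1$, and describes the whole surface.

Local smoothing was first used to solve nonlinear wave equations with $L^q$ data by Rozendaal and Schippa \cite{RS}; see also \cite{HPRY}. The use of the positivity of $\E$ goes back at least to John \cite{John}; see \cite{BS} for comparison arguments. Concentration along light rays is known to obstruct well-posedness for subconformal powers \cite{LS}. Our example shows that for H\"older data it also decides the quintic case.

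\subsection{Outline of the proof}
\begin{itemize}
\item We majorize functions by sums of pieces that are essentially constant at scale $1/N$ and whose fifth powers obey a Frostman condition of dimension $\frac34$. Local smoothing and Huygens' principle put the free wave into the resulting lattice $Z^\kappa$.
\item An incidence bound for lightcones, based on counting intersections of pairs of spheres as in \cite{KW}, shows that $u\mapsto\E(u^5)$ improves regularity in this scale.
\item The linearization at $u^{T,a}$ has an explicit Green function. After removing four symmetry modes it decays in our norms.
\item Following the scheme of \cite{DS12,DS16,Don17}, we solve a modified equation and then choose the parameters so that the modification vanishes.
\item For optimality, we build free waves whose positive part is too large on a thin plank around a light ray and whose negative part is small in $Z^\kappa$.
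\end{itemize}

\subsection{Additional remarks}
Since $\mc B^{s+\epsilon}_q\subset W^{s,q}\times W^{s-1,q}\subset\mc B^s_q$, the threshold is the same in the Sobolev scale. For $2\le q\le20$, asymptotic stability in $\mc B^s_q$ holds if and only if $s>\frac12+\frac1q$. We do not decide the borderline case $s=s_*(q)$ for $q<2$ or $q>20$, and we make no claim about nonradial data in $H^1\times L^2$ itself. The error is measured in $L^5$ because rough free waves need not be locally bounded. The rate $\kappa$ is not claimed to be optimal.

\subsection{Notation}
We write $z=(t,x)\in\R^4$, $B(z,r)$ for open balls in $\R^4$, $\langle z\rangle=1+|z|$, and $u_\pm=\max\{\pm u,0\}$. The letters $L,M,N,R$ denote dyadic numbers $\ge1$. The symbol $\Omega$ stands for a bounded set, and implicit constants may depend on its diameter.

\section{Well-posedness of the Cauchy problem}

\subsection{Function spaces}\label{sec:spaces}
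For measurable $u$ let $u^{(N)}(z):=\|u\|_{L^\infty(B(z,1/N))}$ and
\[ [u]_N^5:=\sup_{z\in\R^4,\ r\ge1/N}\ \Big(\frac Nr\Big)^{\frac34}\int_{B(z,r)}(u^{(N)})^5 . \]
By covering, replacing the radius $1/N$ in $u^{(N)}$ by $C/N$ changes $[u]_N$ by at most a constant factor. For dyadic $\lambda$ with $\lambda N\ge1$ we have
\begin{equation}\label{eq:scale}
[\lambda^{\frac12}u(z_0+\lambda\,\cdot)]_{\lambda N}=[u]_N .
\end{equation}
Taking $r=1/N$ shows $\|u\|_{L^\infty}\lesssim N^{1/2}[u]_N$. For $\kappa>0$ define
\[ \|u\|_{Z^\kappa}:=\inf\Big\{\sup_NN^\kappa[u_N]_N:\ u_N\ge0,\ |u|\le\sum_Nu_N\Big\}. \]
This norm is monotone in $|u|$, countably subadditive, and controls $\|u\|_{L^5(\Omega)}$. Hence $Z^\kappa$ is a Banach lattice. The spaces decrease with $\kappa$, and $Z^\kappa\subset L^\infty$ for $\kappa>\frac12$. Moreover $\|1_\Omega u\|_{Z^\kappa}\lesssim\|u\|_{L^\infty}$. Affine changes of variables act boundedly, with norm controlled by the linear part and its inverse. The inequality between geometric and arithmetic means gives
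\begin{equation}\label{eq:holder}
\big\||u_1\cdots u_5|^{\frac15}\big\|_{Z^\kappa}^5\le\|u_1\|_{Z^\kappa}\cdots\|u_5\|_{Z^\kappa}.
\end{equation}

\begin{lemma}\label{lem:Z}
Let $0<\kappa<\frac12$ and $\|u\|_{Z^\kappa}\le1$.
\begin{enumerate}
\item For dyadic $\lambda\le1$ and $z_0\in\R^4$, $\|1_\Omega\,\lambda^{1/2}u(z_0+\lambda\,\cdot)\|_{Z^\kappa}\lesssim\lambda^\kappa$.
\item If $\varphi:\R^3\to\R$ is continuous, $\eta>0$, and $S=\Omega\cap\{|t-\varphi(x)|\le\eta\}$, then $\int_S|u|^5\lesssim\eta^{3/4}$.
\item The functions $|u|^5$ are uniformly integrable on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $|u|\le\sum u_N$ with $[u_N]_N\le2N^{-\kappa}$. In (1), apply \eqref{eq:scale} to the terms with $\lambda N\ge1$. After rescaling, the other terms are bounded by $C\lambda^{1/2}\sum_{N<1/\lambda}N^{1/2-\kappa}\lesssim\lambda^\kappa$.

For (2), we have $u_N(t,x)^5\le N\int_{|t'-t|<1/(2N)}u_N^{(N)}(t',x)^5dt'$ almost everywhere. Thus $\int_Su_N^5\lesssim\min\{1,N\eta\}N^{-3/4}$, and we sum the fifth roots.

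For (3), note that $\sum_{N\le M}u_N\lesssim M^{1/2}$ and $\|\sum_{N>M}u_N\|_{L^5(\Omega)}\lesssim M^{-3/20}$.
\end{proof}

\subsection{The Duhamel operator}
Let $S_R:=\{|z|<R,\ |t-|x||\le2\}$.

\begin{lemma}\label{lem:inc}
Let $\mu$ be a measure on $\R^4$ with $\mu(B(z,r))\le r^{3/4}$ for all $z$ and all $r\ge1$. Then, uniformly in $R$, $z_0$, and $r\ge1$,
\[ \int_{B(z_0,r)}(R^{-1}1_{S_R}*\mu)^5\lesssim r^{\frac34}. \]
\end{lemma}

\begin{proof}
Put $A_z=z-S_R$ and $\nu(z)=\mu(A_z)\le R^{3/4}$. We first show that, for each fixed $t$,
\begin{equation}\label{eq:shells}
|\{x\in\R^3:y,y'\in A_{(t,x)}\}|\lesssim\frac{R^2}{\langle y-y'\rangle}.
\end{equation}
This set lies in the intersection of two spherical shells of thickness at most $4$ and radius at most $R$. Let $d$ be the distance between their centers. If the intersection is nonempty, the time components of $y,y'$ differ by at most $d+4$, so $\langle y-y'\rangle\lesssim1+d$. In terms of the distances $r_1,r_2$ to the centers, the volume element is $\frac{2\pi}{d}r_1r_2\,dr_1dr_2$. The volume is therefore $\lesssim\min\{R^2,R^2/d\}$, which proves \eqref{eq:shells}.

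Next let $y\in A_z$ and $\rho=(\nu(z)/2)^{4/3}$. At least half of the mass of $A_z$ satisfies $\langle y-y'\rangle\ge\rho$. This is trivial if $\rho<1$, and otherwise it follows from $\mu(B(y,\rho))\le\nu(z)/2$. Hence
\[ \nu(z)^{\frac{10}3}\lesssim\iint_{A_z\times A_z}\langle y-y'\rangle\,d\mu(y)\,d\mu(y'). \]
Let $B$ be a ball of radius $R$, so that $A_z\subset2B$ for $z\in B$. Integrating in $x$ and using \eqref{eq:shells} and $\nu^{5/3}\le R^{5/4}$, we get
\[ \int_{\{x:(t,x)\in B\}}(R^{-1}\nu)^5dx\lesssim R^{-5}R^{\frac54}R^2\mu(2B)^2\lesssim R^{-1}\mu(2B). \]
If $r\le R$, integration in $t$ gives the bound $rR^{-1/4}\le r^{3/4}$. If $r>R$, cover $B(z_0,r)$ by boundedly overlapping balls of radius $R$ to get the bound $\mu(B(z_0,4r))\lesssim r^{3/4}$.
\end{proof}

\begin{proposition}\label{prop:Duh}
If $0<\gamma<5\kappa$, then $\|1_\Omega\,\E(1_\Omega|u|^5)\|_{Z^\gamma}\lesssim\|u\|_{Z^\kappa}^5$.
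\end{proposition}

\begin{proof}
By H\"older's inequality, $(\sum u_N)^5\lesssim_\epsilon\sum N^\epsilon u_N^5$ for all $\epsilon>0$. Since $\E$ is positive, it suffices to prove
\[ [1_\Omega\,\E(1_\Omega w^5)]_N\lesssim\log(2N)\,[w]_N^5\qquad\text{for }w\ge0. \]
By \eqref{eq:scale} we may rescale so that the seminorms are $[\cdot]_1$ and $\Omega$ has diameter $O(N)$. Normalize $[w]_1=1$. The measure $\mu$ with density $\|w\|^5_{L^\infty(B(z,2))}$ satisfies the hypothesis of Lemma \ref{lem:inc} up to a constant, and $(w^{(1)})^5\lesssim1_{B(0,1)}*\mu$. Only the part $E'$ of $E$ in $|z|\lesssim N$ contributes, and
\[ E'*1_{B(0,1)}\lesssim\sum_{R\lesssim N}R^{-1}1_{S_R}. \]
Thus $(1_\Omega\E(1_\Omega w^5))^{(1)}\le E'*(w^{(1)})^5\lesssim\sum_{R\lesssim N}R^{-1}1_{S_R}*\mu$. Apply Lemma \ref{lem:inc} to each of the $O(\log 2N)$ terms.
\end{proof}

\begin{lemma}\label{lem:unique}
Two solutions with the same data agree wherever both are defined. If $u_{\rm lin}$ is locally bounded, then so is $u$. If $T(x_0)>T$, then
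\begin{equation}\label{eq:regular}
\|u\|_{L^5(\Gamma_\lambda(T,x_0))}=o(\lambda^{\frac3{10}})\qquad\text{as }\lambda\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u,\tilde u\in Z^\kappa$, $\kappa<\frac12$, be solutions in a cone, and assume they agree for $t\le t_0$. Take a subcone with tip below $t_0+\lambda$, and let $K$ be its part above $t_0$. On $K$ we have $w:=u-\tilde u=\E(1_K(u^5-\tilde u^5))$. Rescale $K$ by $\lambda$. Lemma \ref{lem:Z}(1), \eqref{eq:holder}, and Proposition \ref{prop:Duh} bound the $Z^\kappa$ norm of the rescaled $1_Kw$ by $C\lambda^{4\kappa}$ times itself. So $w=0$ on $K$ for a small $\lambda$ independent of $t_0$ and $K$, and uniqueness follows.

If $u_{\rm lin}$ is locally bounded, Proposition \ref{prop:Duh} improves $Z^\kappa$ to $Z^{2\kappa}$, and finitely many steps give $\kappa>\frac12$. Finally, \eqref{eq:regular} follows from Lemma \ref{lem:Z}(1).
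\end{proof}

\subsection{The free evolution}
We use two published estimates on bounded time intervals $I$:
\begin{equation}\label{eq:LS}
\|e^{\pm it|\nabla|}f\|_{L^5(I\times\R^3)}\lesssim\|f\|_{W^{\frac25+\epsilon,5}}\quad(\epsilon>0),\qquad
\|e^{\pm it|\nabla|}f\|_{L^5(I\times\R^3)}\lesssim\|f\|_{H^{\frac7{10}}}.
\end{equation}
The first is local smoothing, a consequence of the cone decoupling theorem of Bourgain and Demeter \cite[Theorem 1.2]{BD}; see \cite[Section 1]{RS}. The second is a Strichartz estimate \cite{LS}.

\begin{proposition}\label{prop:free}
Let $1\le q\le\infty$, $0<\kappa<s-s_*(q)$, and $\Omega\subset\{|t|\le2\}$. The free wave $v$ with data $(f,g)$ satisfies $\|1_\Omega v\|_{Z^\kappa}\lesssim\|(f,g)\|_{\mc B^s_q}$.
\end{proposition}

\begin{proof}
For $q<2$ we have $\mc B^s_q\subset\mc B_2^{s-s_*(q)+1}$, so we may assume $q\ge2$. Normalize the data and let $v_N$ be the wave whose data are the Littlewood--Paley pieces $(f_N,g_N)$. The low-frequency part $v_1$ is bounded on $\Omega$. For $N\ge2$ write $g_N=\dv H_N$, where
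\[ \|\partial^\beta f_N\|_{L^q}+\|\partial^\beta H_N\|_{L^q}\lesssim_\beta N^{|\beta|-s}. \]
The waves $N^{-1}\partial_{t,x}v_N$ have data of the same kind. Since $W^{1,5}\subset L^\infty$ on balls in $\R^4$, it suffices to prove
\begin{equation}\label{eq:goal}
\int_{B(z_0,r)}|v_N|^5\lesssim N^{-5\kappa}(r/N)^{\frac34},\qquad 1/N\le r\lesssim1,\quad|t_0|\lesssim1 .
\end{equation}

For $2\le q\le5$, interpolation in \eqref{eq:LS} gives $\|v_N\|_{L^5(I\times\R^3)}\lesssim N^{\frac15+\frac1q+\epsilon-s}$. This is at most $N^{-\frac3{10}-\kappa}$ for small $\epsilon$, which implies \eqref{eq:goal} because $r\ge1/N$.

Let $q\ge5$. By Huygens' principle, $v_N$ on $B(z_0,r)$ depends only on the data in the shell $||x-x_0|-|t_0||\le2r$. Choose a cutoff $\chi$ that equals $1$ near this shell, has support of measure $O(r)$, and satisfies $|\nabla\chi|\lesssim1/r\le N$. Replace the data by $(\chi f_N,\dv(\chi H_N))$. Local smoothing, interpolation between $L^5$ and $W^{1,5}$, and H\"older's inequality give
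\[ \int_{B(z_0,r)}|v_N|^5\lesssim N^{2+5\epsilon-5s}r^{1-\frac5q}=N^{\frac{11}4+5\epsilon-5s}\,r^{\frac14-\frac5q}\,(r/N)^{\frac34}. \]
Now $r^{\frac14-\frac5q}\lesssim\max\{1,N^{\frac5q-\frac14}\}$, so the factor in front of $(r/N)^{3/4}$ is $\lesssim N^{5(s_*(q)+\epsilon-s)}$.
\end{proof}

\section{The Green function}
\noindent In this section the blowup point is the origin. We work in the cone $\{|x|<-t\}$, which is the union of the sets
\[ D_k:=\{|x|<-t,\ 2^{-k}<-t\le2^{1-k}\},\qquad k\in\mathbb Z. \]
Put $u_*=c_3|t|^{-1/2}$, $V=5u_*^4=\frac{15}{4t^2}$, and $\sigma=t^2-|x|^2$.

\subsection{Explicit representation}
The following formula is classical; compare \cite{YG}. Let $P$ be the Legendre function $P_{3/2}$, so that $(\zeta^2-1)P''+2\zeta P'=\frac{15}4P$ and $P(1)=1$. For $t,t'<0$ set
\[ \zeta=\frac{t^2+t'^2-r^2}{2tt'}. \]
Then $\zeta_t^2-\zeta_r^2=(\zeta^2-1)/t^2$ and $\zeta_{tt}-\zeta_{rr}=2\zeta/t^2$. Hence $\frac12P(\zeta)1_{|r|<t-t'}$ is the forward fundamental solution of $\partial_t^2-\partial_r^2-V$ in one space dimension. Since $V$ depends only on $t$, applying $-\frac1{2\pi r}\partial_r$ gives the one in three dimensions. So the forward solution of $(\Box-V)h=F$, that is, of $h=\E(Vh+F)$, is
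\[ \mc GF(z)=\E F(z)+\int K(z,z')F(z')\,dz',\qquad K(z,z')=\frac{P'(\zeta)}{4\pi tt'}\,1_{r<t-t'},\quad r=|x-x'|. \]
The Legendre equation is even in $\zeta$ and has exponents $\frac32$ and $-\frac52$ at infinity. Therefore, for some constant $c$,
\begin{equation}\label{eq:P}
\frac{P'(\zeta)}{4\pi}=c\,(2\zeta)^{\frac12}+O(\zeta^{-\frac32}),\qquad\zeta\ge1 .
\end{equation}
We remove the modes generated by time translations and boosts. Define
\[ \ell_0(F)=\int|t|^{-\frac32}\sigma^{\frac12}F,\qquad\ell_i(F)=\int|t|^{-\frac32}\sigma^{-\frac12}x_iF\quad(i=1,2,3), \]
\[ \tilde{\mc G}F=\mc GF-c|t|^{-\frac32}\Big(\ell_0(F)+\sum_{i=1}^3x_i\ell_i(F)\Big). \]

\subsection{Kernel bounds}
We treat Theorems \ref{thm:main} and \ref{thm:rad} together, using two families of norms:
\begin{itemize}
\item[(G)] $\|\phi\|_k:=\|1_{D_0}2^{-k/2}\phi(2^{-k}\cdot)\|_{Z^\kappa}$ with $0<\kappa<\frac18$;
\item[(R)] $\|\phi\|_k:=\||x|^{1/2}\phi\|_{L^\infty(D_k)}$, for radial $\phi$.
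\end{itemize}
Sources are measured by $\|F\|_k':=\||F|^{1/5}\|_k^5$. In both cases $\|u_*\|_k$ is independent of $k$, and
\begin{equation}\label{eq:prod}
\|\phi_1\cdots\phi_5\|_k'\le\|\phi_1\|_k\cdots\|\phi_5\|_k,\qquad\|\phi\|_k\lesssim2^{-k/2}\|\phi\|_{L^\infty(D_k)}.
\end{equation}

\begin{proposition}\label{prop:Green}
Let $F$ be supported in $D_j$ with $\|F\|_j'\le1$. Then $|\ell_0(F)|\lesssim2^{-j}$. In case \textup{(G)}, $|\ell_i(F)|\lesssim1$ and
\[ \|\tilde{\mc G}F\|_k\lesssim\min\{1,2^{-2\kappa(k-j)}\}. \]
In case \textup{(R)}, $\ell_i(F)=0$ for $i=1,2,3$ and $\|\tilde{\mc G}F\|_k\lesssim2^{-|k-j|/4}$.
\end{proposition}

\begin{proof}
By scaling we may take $j=0$. We have
\begin{equation}\label{eq:layer}
\int_{\{\sigma\le\eta\}}|F|\lesssim\eta^{\frac34},
\end{equation}
by Lemma \ref{lem:Z}(2) in case (G) and by direct integration in case (R). This bounds the functionals. For $k<0$ we have $\mc GF=0$ on $D_k$, so $\|\tilde{\mc G}F\|_k\lesssim2^k+\sum_{i\geq1}|\ell_i(F)|$, as required.

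Let $k\ge0$ and $\lambda=2^{-k}$. In case (G), Proposition \ref{prop:Duh} and Lemma \ref{lem:Z}(1), both with exponent $2\kappa$, give $\|\E F\|_k\lesssim\lambda^{2\kappa}$. In case (R) we have $|\E F|\le\E(|x|^{-5/2})=4|x|^{-1/2}$. If $k\ge3$, the backward lightcone of a point of $D_k$ meets $D_0$ only where $|x'|\ge\frac12$, so $|\E F|\lesssim1$ on $D_k$. Thus $\|\E F\|_k\lesssim\lambda^{1/2}$.

The rest of $\tilde{\mc G}$ has the kernel
\[ \tilde K=K-c|tt'|^{-\frac32}\big(\sigma'^{\frac12}+x\cdot x'\,\sigma'^{-\frac12}\big),\qquad\sigma'=t'^2-|x'|^2 . \]
For $z\in D_k$ and $z'\in D_0$ we claim that
\[ |\tilde K|\lesssim\lambda^{\frac12}\sigma'^{-\frac12}(\lambda+\sigma')^{-1}. \]
Note that $2tt'\zeta=\sigma'+2x\cdot x'+O(\lambda^2)$. If $\sigma'\le C\lambda$, then $\zeta\lesssim1$ and each term of $\tilde K$ is $O(\lambda^{-1/2}\sigma'^{-1/2})$. If $\sigma'>C\lambda$ with $C$ large, then $r<t-t'$, $\zeta\simeq\sigma'/\lambda$, and
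\[ (2tt'\zeta)^{\frac12}=\sigma'^{\frac12}+x\cdot x'\,\sigma'^{-\frac12}+O(\lambda^2\sigma'^{-\frac32}). \]
Together with \eqref{eq:P} this proves the claim. Decomposing dyadically in $\sigma'$ and using \eqref{eq:layer}, we obtain $\int|\tilde K||F|\,dz'\lesssim\lambda^{-1/4}$. By \eqref{eq:prod}, this contributes $O(\lambda^{1/4})$ to the norm.
\end{proof}

\section{The nonlinear problem}
\noindent By translation invariance we first consider $x_0=0$. Let $v$ be the free wave with data $(f,g)-u^1[0]$. We may assume $\delta>0$, and we put $\varepsilon=A\delta$, where $A\geq1$ is a large constant to be chosen. Implicit constants do not depend on $A$. In case (R) we set $\kappa=0$ and $a=0$ throughout, and we ignore $\ell_1,\ell_2,\ell_3$.

\subsection{The modified equation}
Let $p=(T-1,a)$ with $|p|\le\varepsilon$. Let $\Lambda_p$ be the composition of a boost and a time translation such that $\Lambda_p0=(T,0)$ and $u^{T,a}\circ\Lambda_p=u_*$. For small $\varepsilon$,
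\[ \Gamma_p:=\Lambda_p^{-1}\Gamma(T,0)\subset\bigcup_{k\ge0}D_k . \]
Let $v_p$ be the free wave with data $u^1[0]-u^{T,a}[0]$. Taylor expansion of the data and Kirchhoff's formula give
\begin{equation}\label{eq:vp}
v_p=\tfrac{c_3}2(T-1+a\cdot x)(1+\tfrac32t)+O(\varepsilon^2)\quad\text{in }\Gamma(T,0).
\end{equation}
Put $w_p=1_{\Gamma_p}(v+v_p)\circ\Lambda_p$ and $\mc N(\phi)=(u_*+\phi)^5-u_*^5-V\phi$. The function $u$ defined by $u\circ\Lambda_p=u_*+w_p+h$ solves Eq.~\eqref{eq:Duhamel} in $\Gamma(T,0)$ provided that
\begin{equation}\label{eq:h}
h=\mc GF_p(h),\qquad F_p(h):=Vw_p+1_{\Gamma_p}\mc N(w_p+h).
\end{equation}
Indeed, such an $h$ vanishes in the past of $\Gamma_p$, so $\phi=w_p+h$ satisfies $\phi=w_p+\E(1_{\Gamma_p}(V\phi+\mc N(\phi)))$. It remains to add Duhamel's formula for $u^{T,a}$.

Let $\mc X$ be the Banach space of functions on $\bigcup_{k\ge0}D_k$ with norm $\|h\|_{\mc X}=\sup_{k\ge0}2^{\kappa k}\|h\|_k$, and write $\ell=(\ell_0,\dots,\ell_3)$. In case (G), Proposition \ref{prop:free} and Lemma \ref{lem:Z}(1) give
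\begin{equation}\label{eq:w}
\|1_{\Gamma_p}v\circ\Lambda_p\|_{\mc X}\lesssim\delta,\qquad\|w_p\|_{\mc X}\lesssim\varepsilon ,
\end{equation}
where the second bound also uses \eqref{eq:vp}. In case (R) these bounds follow from the hypothesis on $v$.

\begin{lemma}\label{lem:mod}
For small $\varepsilon$ and $|p|\le\varepsilon$, the equation $h=\tilde{\mc G}F_p(h)$ has a solution $h_p$ with $\|h_p\|_{\mc X}\lesssim\varepsilon$, and $p\mapsto\ell(F_p(h_p))$ is continuous.
\end{lemma}

\begin{proof}
Summing Proposition \ref{prop:Green} over $j\ge0$ yields
\begin{equation}\label{eq:lin}
\|\tilde{\mc G}F\|_{\mc X}+|\ell(F)|\lesssim\sup_{j\geq0}2^{\kappa j}\|F\|_j'.
\end{equation}
Apply this and \eqref{eq:prod} to each monomial in $F_p$. For $h,\tilde h$ in the unit ball we obtain
\begin{align*}
\|\tilde{\mc G}F_p(h)\|_{\mc X}&\le C_1\varepsilon+C(\varepsilon+\|h\|_{\mc X})^2,\\
\|\tilde{\mc G}F_p(h)-\tilde{\mc G}F_p(\tilde h)\|_{\mc X}&\le C(\varepsilon+\|h\|_{\mc X}+\|\tilde h\|_{\mc X})\|h-\tilde h\|_{\mc X}.
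\end{align*}
So the map is a contraction on the ball of radius $2C_1\varepsilon$, uniformly in $p$.

Call a bounded family in $\mc X$ \emph{good} if it depends continuously on $p$ in each $L^5(D_k)$. The family $w_p$ is good because $v\in L^5_{\rm loc}$. If $h=h(p)$ is good, then $F_p(h)$ is continuous in each $L^1(D_j)$. By \eqref{eq:layer}, the layers $\sigma\le\eta$ contribute uniformly little to $\ell$, and so do the sets $D_j$ with $j$ large. Hence $\ell(F_p(h))$ is continuous.

The operator $\mc G$ is bounded from $L^1(D_j)$ to $L^1(D_k)$ and vanishes for $j>k$. So $\tilde{\mc G}F_p(h)$ is continuous in $L^1(D_k)$. Its fifth power is uniformly integrable, by Lemma \ref{lem:Z}(3) in case (G) and by domination in case (R). It is therefore good. Thus all Picard iterates starting from $0$ are good, and so is their uniform limit $h_p$.
\end{proof}

\subsection{Variation of blowup time and boost}

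\begin{lemma}\label{lem:param}
If $A$ is large and then $\delta$ is small, there is a $p$ with $|p|\le\varepsilon$ and $\ell(F_p(h_p))=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:vp}, \eqref{eq:w}, and \eqref{eq:lin},
\[ \ell(F_p(h_p))=J(p)\,p+O(\delta+\varepsilon^2). \]
Here the columns of $J(p)$ are $\frac{c_3}2\ell\big(V1_{\Gamma_p}[(1+\frac32t)e]\circ\Lambda_p\big)$ with $e=1,x_1,x_2,x_3$. By dominated convergence, $J(p)\to J(0)$ as $p\to0$. The matrix $J(0)$ is diagonal by parity, and its diagonal entries are integrals of positive functions. Consequently, the continuous map $p\mapsto p-J(0)^{-1}\ell(F_p(h_p))$ takes values of size $O(\varepsilon/A)+o(\varepsilon)$. It maps the ball $|p|\le\varepsilon$ into itself, and Brouwer's theorem gives a fixed point.
\end{proof}

For this $p$ the function $h_p$ solves \eqref{eq:h}. We obtain a solution $u$ of Eq.~\eqref{eq:Duhamel} in $\Gamma(T,0)$ with
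\begin{equation}\label{eq:result}
|T-1|+|a|+\|1_{\Gamma_p}(u-u^{T,a})\circ\Lambda_p\|_{\mc X}\lesssim\delta .
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
Each smaller cone meets only finitely many of the sets $\Lambda_pD_k$, so $u$ is a solution in the sense of Section \ref{sec:rough}. Summing \eqref{eq:result} over $k$ gives
\[ \|u-u^{T,a}\|_{L^5(\Gamma_\lambda(T,0))}\lesssim\delta\lambda^{\frac3{10}+\kappa},\qquad\text{while}\qquad\|u^{T,a}\|_{L^5(\Gamma_\lambda(T,0))}\simeq\lambda^{\frac3{10}}. \]
Thus \eqref{eq:regular} fails, and $T=T(0)$. The same argument applies at every $x_0$ and gives a boost parameter $a(x_0)=O(\delta)$. By uniqueness the solutions glue together. It remains to show that $a=\nabla T$ and that $a$ is H\"older continuous.

By its definition, $T$ is $1$-Lipschitz. Let $d=|x_1-x_0|\le\frac1{10}$, and let $U_0,U_1$ be the profiles at the points $x_0,x_1$. The ball $B=B((T(x_0)-5d,x_0),d)$ lies in both cones, so $\|U_0-U_1\|_{L^5(B)}\lesssim\delta d^{\frac3{10}+\kappa}$. The affine functions
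\[ Y_i:=c_3^2U_i^{-2}=(1-|a(x_i)|^2)^{-\frac12}\big(T(x_i)-t+a(x_i)\cdot(x-x_i)\big) \]
are comparable to $d$ on $B$. Hence the mean of $|Y_0-Y_1|$ over $B$ is $O(\delta d^{1+\kappa})$. It follows that $Y_0-Y_1$ is $O(\delta d^{1+\kappa})$ on $10B$ and has gradient $O(\delta d^\kappa)$. Comparing gradients and evaluating at $(T(x_1),x_1)$, we find
\[ |a(x_1)-a(x_0)|\lesssim\delta d^\kappa,\qquad|T(x_1)-T(x_0)-a(x_0)\cdot(x_1-x_0)|\lesssim\delta d^{1+\kappa}. \]
This completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:rad}}
Existence and the bound $|u-u^T|\lesssim\delta|x|^{-1/2}$ are \eqref{eq:result} in case (R). Put $b_k=\omega_k(u-u^T)$. Proposition \ref{prop:Green} and \eqref{eq:prod} give
\[ b_k\lesssim\sum_{j\ge0}2^{-|k-j|/4}\big(\omega_j(v)+\delta2^{-j/2}+\delta b_j\big). \]
Multiply by $2^{-|m-k|/8}$, sum over $k$, and absorb the last term. This proves \eqref{eq:env}.

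Finally, let $u,\tilde u$ be two solutions in the stated class. On a smaller cone, $w=|u-\tilde u|$ satisfies $w\le\E((\frac18|x|^{-2}+C)w)$. Suppose $w=0$ for $t\le t_0$, and let $b$ be the supremum of $|x|^{1/2}w$ over $t\le t_0+\tau$. Since $\E(|x|^{-5/2})=4|x|^{-1/2}$ and $|x|^{-1/2}$ is superharmonic, $b\le(\frac12+C\tau^2)b$. So $b=0$ for a small fixed $\tau$, and we iterate. \qed

\section{Optimality}
\noindent We use the coordinates $\xi_\pm=\frac12(t\pm x_1)$ and $x_\perp=(x_2,x_3)$, in which $\Box=\partial_{\xi_+}\partial_{\xi_-}-\Delta_{x_\perp}$. An \emph{$(\alpha,\beta)$-box} is a translate of
\[ \{|\xi_+|<\alpha,\ |\xi_-|<\beta,\ |x_\perp|<\sqrt{\alpha\beta}\}. \]
For a box $Q$ we write $\frac12Q$ for the concentric box of half the size. Let $\Gamma=\Gamma(\frac12,0)$.

\subsection{A necessary condition for existence}

\begin{lemma}\label{lem:nec}
Fix $0<\kappa<\frac12$. Let $v$ be the free wave of a smooth perturbation of $u^1[0]$. Assume that $T(0)>\frac12$ and that $\|1_\Gamma v_-\|_{Z^\kappa}$ is sufficiently small. Then every $(\alpha,\beta)$-box $Q\subset\Gamma$ satisfies
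\[ \int_{\frac12Q}v_+^5\lesssim(\alpha\beta)^{\frac34}+\beta^{\frac34}\|1_\Gamma v_-\|_{Z^\kappa}^5 . \]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:unique}, $u$ is bounded on $\Gamma$. The free wave with data $u^1[0]$ is $c_3(1+\frac t2)>0$, so $u\ge v-\E(1_\Gamma u_-^5)$ in $\Gamma$. Proposition \ref{prop:Duh} and a contraction argument give $\underline u\ge0$ with
\[ \underline u=1_\Gamma(v_-+\E\underline u^5),\qquad\|\underline u\|_{Z^\kappa}\le2\|1_\Gamma v_-\|_{Z^\kappa}. \]
The bounded function $w=1_\Gamma(u_--\underline u)_+$ satisfies $w\le\E(5u_-^4w)$, and iteration gives $w=0$. Thus $u_-\le\underline u$ and $u\ge v-\underline u$ in $\Gamma$.

Let $\psi$ be the cube of a bump function adapted to $Q$ and equal to $1$ on $\frac12Q$. Then $|\Box\psi|\lesssim(\alpha\beta)^{-1}\psi^{1/5}$, and $|Q|\simeq(\alpha\beta)^2$. By the equation and Young's inequality,
\[ \int\psi|u|^5-2\int\psi u_-^5=\int u\,\Box\psi\le\frac12\int\psi|u|^5+C(\alpha\beta)^{\frac34}. \]
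Hence $\int_{\frac12Q}v_+^5\lesssim(\alpha\beta)^{3/4}+\int_Q\underline u^5$. The box lies in an $O(\beta)$-neighborhood of a null hyperplane, so Lemma \ref{lem:Z}(2) finishes the proof.
\end{proof}

\subsection{Waves focusing along a light ray}
For $\omega\in\R^2$ put
\[ \Theta=\xi_++x_\perp\cdot\omega+\xi_-|\omega|^2,\qquad y=(\xi_-,x_\perp). \]
The spacetime gradient of $\Theta$ is null. Hence, for $\chi\in C_c^\infty(\R^2)$ and $G\in C_c^\infty(\R)$,
\[ W_\chi[G]:=\int\chi(\omega)G'(\Theta)\,d\omega \]
is a free wave. These waves are variants of the focus wave modes of Brittingham \cite{Brit}.

\begin{lemma}\label{lem:W}
We have $|W_\chi[G]|\le C_\chi\|G\|_{L^\infty}/|y|$.
\end{lemma}

\begin{proof}
If $|\xi_-|\le c|x_\perp|$ with $c$ small, then $|\nabla_\omega\Theta|\simeq|y|$ and $|\nabla^2_\omega\Theta|\lesssim|y|$ on the support of $\chi$. One integration by parts gives the bound. Otherwise $|\xi_-|\simeq|y|$ and $\Theta=\Theta_0+\xi_-|\omega-\omega_0|^2$ with $|\omega_0|\lesssim1$. In polar coordinates about $\omega_0$,
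\[ W_\chi[G]=\pi\int_0^\infty\bar\chi(\sqrt\rho)\,G'(\Theta_0+\xi_-\rho)\,d\rho , \]
where the circular mean $\bar\chi$ has total variation $O(1)$. Again we integrate by parts.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
In part (a) we may assume that $s$ is close to $s_*(q)$. Fix $s<s'<s_*(q)$. In each of the three ranges of $q$ we construct perturbations of norm $O(N^{s-s'})$ that violate Lemma \ref{lem:nec} for large $N$. We multiply the data by a fixed cutoff equal to $1$ on $|x|\le1$, which does not change $v$ in $\Gamma$. Let $\varphi\in C_c^\infty(-\frac12,\frac12)$ be nonnegative and equal to $1$ near $0$.

\emph{The case $q\ge20$.} Here $s'<\frac{11}{20}$, so we can choose $\theta\in(0,1)$ with
\begin{equation}\label{eq:theta}
5s'-\tfrac74<\theta<\tfrac{20}{11}s'.
\end{equation}
Let $M\simeq N^\theta$ and $h=N^{-s'}$. Define a sawtooth function $G\in C_c^\infty(\frac1{16},\frac3{16})$ by
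\[ G'(\tau)=h\sum_{|j/M-1/8|\le1/64}\big[N\varphi(N(\tau-\tfrac jM))-M\varphi(M\tau-j)\big]. \]
The summands have disjoint supports and mean zero. Therefore $|G|\lesssim h$, $|G'|\lesssim hN$, and $G'\ge-ChM$. Let $v=W_\chi[G]$ with $\chi\ge0$ and $\int\chi=1$.

We have $\partial_tv=\dv H$ with $H=W_{\chi e}[G]$, where $e(\omega)=\nabla_x\Theta/\partial_t\Theta$. At $t=0$, $|\Theta|\lesssim|x|$ on the support of $\chi$, and $|y|\ge|x|/2$. So $v(0,\cdot)$ and $H(0,\cdot)$ vanish on a fixed ball around the origin. By Lemma \ref{lem:W} they are $O(h)$ elsewhere, and their gradients are $O(hN)$. Hence the localized data have norm $O(hN^s)$ in $\mc B^s_q$.

By Lemma \ref{lem:W} and the lower bound on $G'$, we have in $\Gamma$
\[ v_-\lesssim h\min\{M,|y|^{-1}\}\lesssim h\sum_{L\le M}L\,1_{|y|\le1/L}. \]
Directly from the definition, $[L\,1_{\Gamma\cap\{|y|\le1/L\}}]_L^5\lesssim L^{11/4}$. Thus $\|1_\Gamma v_-\|_{Z^\kappa}\lesssim hM^{\frac{11}{20}+\kappa}$. For small $\kappa$ this tends to $0$, by the upper bound in \eqref{eq:theta}.

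On the other hand, $v\gtrsim hN$ wherever $|\xi_+-\frac jM|+|y|\le c/N$ for one of the indices $j$ above. Let $Q\subset\Gamma$ be the $(\frac1{16},\frac1N)$-box centered at $\xi_+=\frac18$, $y=0$. Then
\[ \int_{\frac12Q}v_+^5\gtrsim M(hN)^5N^{-4}\simeq N^{1-5s'+\theta}. \]
By the lower bound in \eqref{eq:theta}, this is much larger than $N^{-3/4}$. So $T(0)\le\frac12$ by Lemma \ref{lem:nec}.

\emph{The case $2\le q<20$.} Let $h=N^{\frac1q-s'}$ and $G'(\tau)=hN\varphi(N(\tau-\frac18))$, with $G=0$ for $\tau<0$. Take $v=(G(t+r)-G(t-r))/r\ge0$. Its data are
\[ \big(G/r,\ \dv(xG/r^2)-G/r^2\big). \]
The function $G$ is a step of height $O(h)$, smoothed at scale $1/N$, and $\frac1q<s<1$. Hence the localized data have norm $O(hN^{s-1/q})$. On a ball of radius $c/N$ about $(\frac18,0)$ we have $v\gtrsim N^{b}$, where $b=1+\frac1q-s'>\frac12$. If $T(0)>\frac12$, Lemma \ref{lem:nec} with $\alpha=\beta\simeq1/N$ gives $N^{5b-4}\lesssim N^{-3/2}$, which is false for large $N$.

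\emph{The case $q<2$.} Take the data $(0,N^{b+1}\varphi(N|x|))$ with $b=\frac3q-s'>\frac12$. Their norm is $O(N^{s-s'})$, and $v\ge0$. Moreover $v=N^{b+1}t$ for $t+|x|\le c/N$. We conclude as in the previous case. This proves (a).

For (b), let $\vartheta>0$ and
\[ u=c_3Y^{-\frac12},\qquad Y=(1-t)\cosh\vartheta+\sqrt{(1-t)^2-|x|^2}\,\sinh\vartheta . \]
A direct computation gives $\frac32(Y_t^2-|\nabla Y|^2)-Y\Box Y=\frac32$. This means that $u$ is a smooth solution in $\Gamma(1,0)$. It is self-similar, differs from every $u^{1,a}$, and violates \eqref{eq:regular} at $T=1$. So $T(0)=1$.

On the unit ball, $u[0]-u^1[0]$ has the form
\[ \big(\varphi_1+\varphi_2(1-|x|^2)_+^{\frac12},\ \varphi_3+\varphi_4(1-|x|^2)_+^{-\frac12}\big), \]
where the $\varphi_i\in C_c^\infty(\R^3)$ can be chosen to tend to $0$ with $\vartheta$. Since $(1-|x|^2)_+^{\pm1/2}\in B^{\pm1/2+1/q}_{q,\infty}$, this expression tends to $0$ in $\mc B_q^{1/2+1/q}$. \qed

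\begin{thebibliography}{99}
\bibitem{BS} M.~Beceanu and A.~Soffer, A positivity criterion for the wave equation and global existence of large solutions, arXiv:1605.07713.
\bibitem{BCT} P.~Bizo\'n, T.~Chmaj, and Z.~Tabor, On blowup for semilinear wave equations with a focusing nonlinearity, \emph{Nonlinearity} 17 (2004).
\bibitem{BD} J.~Bourgain and C.~Demeter, The proof of the $l^2$ decoupling conjecture, \emph{Ann. of Math.} 182 (2015).
\bibitem{Bri} B.~Bringmann, Stable blowup for the focusing energy critical nonlinear wave equation under random perturbations, arXiv:2002.07352.
\bibitem{Brit} J.~N.~Brittingham, Focus waves modes in homogeneous Maxwell's equations: transverse electric mode, \emph{J. Appl. Phys.} 54 (1983).
\bibitem{CF} L.~Caffarelli and A.~Friedman, The blow-up boundary for nonlinear wave equations, \emph{Trans. Amer. Math. Soc.} 297 (1986).
\bibitem{Don17} R.~Donninger, Strichartz estimates in similarity coordinates and stable blowup for the critical wave equation, \emph{Duke Math. J.} 166 (2017); arXiv:1509.02041.
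\bibitem{DR} R.~Donninger and Z.~Rao, Blowup stability at optimal regularity for the critical wave equation, arXiv:1811.08130.
\bibitem{DS12} R.~Donninger and B.~Sch\"orkhuber, Stable self-similar blow up for energy subcritical wave equations, \emph{Dyn. Partial Differ. Equ.} 9 (2012).
\bibitem{DS16} R.~Donninger and B.~Sch\"orkhuber, On blowup in supercritical wave equations, \emph{Comm. Math. Phys.} 346 (2016).
\bibitem{HPRY} A.~Hassell, P.~Portal, J.~Rozendaal, and P.-L.~Yung, Function spaces for decoupling, arXiv:2302.12701.
\bibitem{John} F.~John, Blow-up of solutions of nonlinear wave equations in three space dimensions, \emph{Manuscripta Math.} 28 (1979).
\bibitem{KL} I.~Kadar and W.~Li, Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations, arXiv:2602.02715.
\bibitem{KW} L.~Kolasa and T.~Wolff, On some variants of the Kakeya problem, \emph{Pacific J. Math.} 190 (1999).
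\bibitem{LS} H.~Lindblad and C.~D.~Sogge, On existence and scattering with minimal regularity for semilinear wave equations, \emph{J. Funct. Anal.} 130 (1995).
\bibitem{Ost} M.~Ostermann, Stable blowup for focusing semilinear wave equations in all dimensions, arXiv:2304.08187.
\bibitem{RS} J.~Rozendaal and R.~Schippa, Nonlinear wave equations with slowly decaying initial data, arXiv:2203.06412.
\bibitem{Wal1} D.~Wallauch, Strichartz estimates and blowup stability for energy critical nonlinear wave equations, arXiv:2204.03388.
\bibitem{Wal2} D.~Wallauch, On Strichartz estimates and optimal blowup stability of supercritical wave equations, arXiv:2411.15939.
\bibitem{YG} K.~Yagdjian and A.~Galstian, Fundamental solutions for the Klein--Gordon equation in de Sitter spacetime, \emph{Comm. Math. Phys.} 285 (2009).
\end{thebibliography}

\end{document}
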